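\documentclass{amsart}

\usepackage{amssymb, hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\PP{\mathcal{P}}
\def\TT{\mathcal{T}}
\DeclareMathOperator{\hol}{hol}

\title[Residual topological mixing]{Residual topological mixing in families of polygonal billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Answering a question of Chaika and Forni, we show that there are polygons whose billiard flow is topologically mixing. For every $n\geq 3$ such $n$-gons are dense in the space of all $n$-gons and residual in a nonempty open subset of it. They are also residual among isosceles triangles and among right triangles.
\end{abstract}
\maketitle

\section{Introduction}

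A polygonal billiard is the motion of a point which travels at unit speed inside a polygon and reflects off its sides. The phase space is three-dimensional, recording a position and a direction. In a square each trajectory takes at most four directions, and the phase space splits into invariant tori. It splits into invariant surfaces in the same way for every \emph{rational} polygon, one whose angles are rational multiples of $\pi$, so these billiards are not even transitive. Nevertheless, approximation by rational polygons has been the main tool for understanding the others. Zemlyakov and Katok used it to show that a residual set of polygons is topologically transitive \cite{ZK}, and Kerckhoff, Masur, and Smillie to show that a residual set is ergodic \cite{KMS}. Bobok and Troubetzkoy proved that the billiard map is generically topologically weakly mixing \cite{BT}, and Chaika and Forni proved that the flow is generically weakly mixing \cite{CF}. Two recent preprints dispense with genericity: Forni's gives a periodic trajectory in every polygon \cite{Fo}, and one by OpenAI gives weak mixing in every triangle with an irrational angle \cite{OA}.

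Properties which concern \emph{every} large time have been harder to reach. Weak mixing makes the image of one open set meet another for a set of times of density one, while topological mixing asks that this happen for all large times. The gap is a real one: almost every exchange of three intervals in reverse order is weakly mixing \cite{KS}, but none is topologically mixing \cite{BC}. Chaika constructed a topologically mixing exchange of four intervals \cite{Ch}, and Chaika and Fickenscher found residual sets of topologically mixing interval exchanges \cite{ChFi}. For polygons, the experiments of Casati and Prosen suggest that irrational triangles are mixing \cite{CP}. Bobok and Troubetzkoy suggested that some irrational polygon might be topologically mixing \cite{BT}, and Chaika and Forni list the existence of such a polygon among the open questions of the subject \cite[\S1.2]{CF}. To our knowledge no example was known.

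In this article we show that topologically mixing $n$-gons exist, and are dense, for every $n \geq 3$. The approach is adapted from the work of Ralston and Troubetzkoy on group extensions of translation flows \cite{RT}. They flow in directions very close to that of a cylinder, use equidistribution to choose where marked points fall in the cylinder, and carry the resulting finite-time information from a dense set of periodic surfaces to a residual set. They use this control to produce essential values; we use it to produce trajectories of prescribed length. Since we need all large lengths, our cylinders must lie in the limiting polygon itself. They are supplied by trajectories perpendicular to a side, a mechanism developed in \cite{Bo, GSV, CHK, Tr}.

\section{Background and Details of the Unfolding}\label{section - background}

Let $\PP_n \subset \mathbb{C}^n$ be the open set of simple $n$-gons, not necessarily convex, with no angle equal to $\pi$ and with vertices $v_1,\ldots,v_n$ listed counterclockwise. The side $s_i$ joins $v_i$ to $v_{i+1}$. We write $w_i=v_{i+1}-v_i$, and $a_i \in \R/\pi\Z$ for the direction of $s_i$.

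The billiard flow $\Phi_t$ of $P \in \PP_n$ is defined along each trajectory until it meets a vertex, and it preserves Lebesgue measure on $P\times \mathbb{S}^1$. A trajectory segment joining two vertices is a \emph{generalized diagonal}; we count the sides among these. A segment which avoids the vertices varies continuously with its initial condition and with $P$. A corner of angle $\vartheta$ allows at most $\lceil \pi/\vartheta\rceil$ consecutive reflections, so the number of reflections in a given time is bounded, locally uniformly in $P$.

The letters $U$, $V$, $W$ will denote nonempty open subsets of $\operatorname{int}(P)\times\mathbb{S}^1$. For such a set $V$ and $t \geq 0$, the preimage $\Phi_t^{-1}V$ in $\operatorname{int}(P)\times\mathbb{S}^1$ is again nonempty and open. Let
\[ \TT(U,V)=\{t>0 : \text{$\Phi_t(x)$ is defined and lies in $V$ for some $x \in U$}\}.\]

\begin{definition}
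The polygon $P$ is \emph{topologically mixing} if every $\TT(U,V)$ contains a half-line. It is \emph{topologically weakly mixing} if any two sets $\TT(U_1,V_1)$ and $\TT(U_2,V_2)$ intersect.
\end{definition}

Our category arguments will take place in families of polygons whose angles obey linear relations.

\begin{definition}[Linear families]
Let $r \geq 1$, and let $k_1,\ldots,k_n \in \Z^r$ be vectors whose differences generate $\Z^r$. The corresponding \emph{linear family} is the set $\PP$ of all $P\in\PP_n$ for which there is an $\alpha \in \R^r$ with
\[ a_i-a_j \equiv \langle k_i-k_j,\alpha\rangle \pmod \pi \qquad \text{for all $i,j$}.\]
\end{definition}

The side lengths are unrestricted. For example, $\PP_n$ is itself a linear family with $r=n-1$, and the isosceles triangles with base $s_1$ form the family given by $(k_1,k_2,k_3)=(0,1,-1)$. The vector $\alpha$ is determined modulo $\pi\Z^r$. Together with $a_1$ and the signed distances from the origin to the lines of the sides, it gives local coordinates on $\PP$. Thus $\PP$ is a manifold, hence a Baire space, and the rational polygons ($\alpha \in \pi\mathbb{Q}^r$) are dense in it.

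We now describe the unfolding of $P\in\PP$. After rotating $P$ and translating the $k_i$, assume that $w_1>0$ and $k_1=0$. Then $a_i \equiv\langle k_i,\alpha\rangle$, and $k_2 \neq 0$ because $s_2$ is not horizontal. For $h \in \Z^r$ put $z^h=e^{2i\langle h,\alpha\rangle}$, so that $\overline{w_i}=z^{-k_i}w_i$. Take disjoint copies of the polygons
\[ P_h^+=z^hP, \qquad P_h^-=z^h\overline{P} \qquad (h \in \Z^r),\]
where the bar is complex conjugation. We call them the \emph{sheets of level $h$}. Glue the $i$-th side of $P_h^+$ to the $i$-th side of $P^-_{h+k_i}$ by a translation, and remove the vertices. The result is a connected translation surface $M$ of infinite area. A straight line in $M$ with direction $\theta$ projects to a billiard trajectory, whose direction while the line is in $P_h^{\pm}$ is
\begin{equation}\label{eqn - direction}
\pm\bigl(\theta-2\langle h,\alpha\rangle\bigr).
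\end{equation}
We say that the line \emph{enters} $W$ if this trajectory does. A set of sheets is \emph{connected} if any two of its members are joined by a chain of members, each sharing an edge with the next.

A \emph{saddle connection} is an open segment in $M$ joining two vertices; there are countably many. A closed vertical leaf lies in a maximal open \emph{cylinder} of such leaves, bounded by finitely many vertical saddle connections.

The surface $M$ has two kinds of symmetry. For each $h$, multiplication by $z^h$ shifts all levels by $h$. Complex conjugation maps $P_h^{\pm}$ to $P_{-h}^{\mp}$, and so defines an isometric involution $\tau$ of $M$ which exchanges up and down but preserves left and right. Its fixed set $F$ contains the first side of $P_0^+$, and it contains a horizontal segment around each of its points. A vertical leaf through a point of $F$ is symmetric about that point. In particular, a vertical leaf which meets $F$ at two different times is closed.

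When $P_0$ is rational, the reflections in its sides generate a finite group $G_0$ acting on $\mathbb{S}^1$. The flow on $P_0 \times G_0\theta$ is then covered by the flow in direction $\theta$ on a closed translation surface made of $|G_0|$ copies of $P_0$. We will use two results about closed translation surfaces, on which a nonempty finite set containing the cone points has been marked as the set of vertices.
\begin{enumerate}
\item[(I)] Cutting along the saddle connections in a direction $\theta$ leaves finitely many pieces. Each is either a cylinder, or is \emph{minimal}: every infinite ray in direction $\theta$ in the piece is dense in it \cite{ZK, MT}. In particular, if $P_0$ has no generalized diagonal with direction in $G_0\theta$, then every infinite trajectory in $P_0\times G_0\theta$ is dense there.
\item[(II)] On every closed connected translation surface, for almost every pair $(\theta_1,\theta_2)$, the product of the flows in directions $\theta_1$ and $\theta_2$ is ergodic for the product of the area measures \cite[Theorem 1.2]{CF}.
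\end{enumerate}

A trajectory which meets a side perpendicularly twice is periodic; we call it a \emph{perpendicular periodic trajectory}. Suppose that a trajectory leaves $s_{i_0}$ perpendicularly and then meets $s_{i_1},\ldots,s_{i_q}$. A reflection in $s_i$ changes a direction $\phi$ to $2a_i-\phi$. Hence the last collision is perpendicular exactly when
\begin{equation}\label{eqn - relation}
a_{i_0}+2\sum_{j=1}^{q-1}(-1)^ja_{i_j}+(-1)^qa_{i_q}\equiv 0 \pmod \pi .
\end{equation}
Write the left side as $\sum_i \nu_ia_i$ with $\nu \in \Z^n$. Then $\sum \nu_i=0$ and $\sum|\nu_i|\leq 2q$, so $|\nu_i| \leq q$ for each $i$. A perpendicular periodic trajectory persists in all nearby polygons which satisfy its relation \eqref{eqn - relation}.

\begin{lemma}\label{lemma - dense supply}
Every nonempty open subset of $\PP_n$ contains a nonempty, relatively open subset of a linear family, all of whose members have a perpendicular periodic trajectory.
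\end{lemma}
\begin{proof}
For a large odd prime $N$, the open set contains a polygon $P_0$ with every $a_i \in (\pi/N)\Z$. Let $E$ be the set of inward unit vectors on the sides of $P_0$ which make an angle $m\pi/N$ with the normal, where $|m|\leq (N-1)/2$. The billiard map preserves $E$ and the measure $\cos(m\pi/N)\,dx$ on it. If $\ell$ is the perimeter, then the perpendicular vectors have measure $\ell$, while $E$ has measure
\[ \ell\sum_{|m|\leq (N-1)/2}\cos\frac{m\pi}{N}=\frac{\ell}{\sin(\pi/2N)}<N\ell .\]
By Kac's lemma, some perpendicular vector becomes perpendicular again after $q<N$ collisions. Let $\nu$ be its vector of coefficients.

If $\nu=0$, the trajectory persists near $P_0$ in the family $\PP_n$. Otherwise the greatest common divisor of the $\nu_i$ is less than $N$, and so is prime to $N$. Dividing by it gives a primitive vector $\nu'$, and $P_0$ still satisfies $\sum \nu_i'a_i\equiv 0 \pmod \pi$. This condition defines a linear family. Indeed, the lattice $\{m \in \Z^n: \sum m_i=0\}$ modulo $\Z\nu'$ is isomorphic to $\Z^{n-2}$, and we take for $k_i$ the image of the $i$-th basis vector of $\Z^n$ minus the first. The trajectory persists near $P_0$ in this family.
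\end{proof}

A trajectory with $\nu=0$ is \emph{stable}: it survives every small change of the polygon. Stable trajectories are studied in \cite{GSV}; we check one example for completeness.

\begin{lemma}\label{lemma - stable}
For each $n \geq 3$, some convex $n$-gon has a stable perpendicular periodic trajectory.
\end{lemma}
\begin{proof}
Take the isosceles triangle with apex $0$, base $s_1$ on the line $y=-1$, and angle $\pi/2-\eta$ at the apex, where $\eta>0$ is small. Unfold it upward along the line $x=-\sin 2\eta$. This line passes just to the left of the apex, crosses $s_3$ and $s_2$, and reaches the copy of $s_1$ whose midpoint is $ie^{2i\eta}$. Beyond it lies the apex $2ie^{2i\eta}$, whose real part is $-2\sin 2\eta$. The line passes just to the right of this apex, again crosses $s_3$ and $s_2$, and reaches a horizontal copy of $s_1$ near its midpoint. The itinerary is $1,3,2,1,3,2,1$, for which $\nu=0$. For $n>3$, cut off small corners which the trajectory does not meet.
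\end{proof}

Our main result says that, generically, one such trajectory is enough.

\begin{theorem}[Residual Topological Mixing]\label{theorem - main}
Every linear family contains a residual set $\mathcal{R}$ such that each polygon in $\mathcal{R}$ with a perpendicular periodic trajectory is topologically mixing.
\end{theorem}

\begin{corollary}\label{corollary - main}
Let $n \geq 3$. The topologically mixing polygons are
\begin{enumerate}
\item dense in $\PP_n$,
\item residual in a nonempty open set of convex $n$-gons, and
\item residual among isosceles triangles and among right triangles.
\end{enumerate}
\end{corollary}
\begin{proof}
The first two claims follow from the theorem and Lemmas \ref{lemma - dense supply} and \ref{lemma - stable}. In every isosceles triangle, the perpendiculars from the midpoint of the base to the two legs form a periodic trajectory, so the theorem applies to that whole family. Finally, each right triangle is half of an isosceles triangle. Folding sends trajectories of the latter to trajectories of the former, apart from those through the midpoint of the base, which a small perturbation avoids. So topological mixing passes to the right triangle.
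\end{proof}

We do not prove that the topologically mixing polygons are residual in all of $\PP_n$. By Theorem \ref{theorem - main}, this would follow if the polygons with a stable perpendicular periodic trajectory were dense. Mixing in the sense of measure is not addressed here.

\section{Proof of Residual Topological Mixing}

Fix a linear family. There are only $n$ choices for the side which the periodic trajectory meets perpendicularly, so after relabeling we may suppose that it is $s_1$. Rotations do not affect the dynamics, so from now on $\PP$ denotes the part of the family with $w_1>0$, and $k_1=0$.

\begin{definition}\label{definition - generic}
We call $P \in \PP$ \emph{generic} if it has the following properties.
\begin{enumerate}
\item[(G1)] $P$ is topologically weakly mixing.
\item[(G2)] For every infinite connected set $\mathcal{S}$ of sheets, every direction $\theta$ and every $W$, there is a sheet in $\mathcal{S}$ such that every infinite ray in direction $\theta$ starting in the interior of this sheet enters $W$.
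\item[(G3)] If $f_1,\ldots,f_n$ are Laurent polynomials in $r$ variables with integer coefficients and $\sum f_i(z)w_i=0$ for $P$, then the same equation holds on a neighborhood of $P$ in $\PP$.
\end{enumerate}
\end{definition}

By a \emph{box} we mean a product $W=D\times I$ of an open disc and an open arc, each chosen from a fixed countable base. A box is \emph{admissible} for $P$ if $\overline{D}\subset\operatorname{int}(P)$, which is an open condition on $P$. It suffices to verify (G1) and (G2) for admissible boxes. We begin with the information which passes from a rational polygon to its neighbors.

\begin{lemma}\label{lemma - small balls}
Let $P_0 \in \PP$ be rational, and let $W$ be a box admissible for $P_0$. There are a direction $\phi$, a number $\rho>0$ and a neighborhood $\mathcal{N}$ of $P_0$ such that, for all $P \in \mathcal{N}$, every infinite trajectory of $P$ whose initial direction is within $\rho$ of $G_0\phi$ enters $W$.
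\end{lemma}
\begin{proof}
Write $W=D\times I$, and choose $\phi\in I$ so that $P_0$ has no generalized diagonal with direction in $G_0\phi$. By (I), every infinite trajectory in $P_0 \times G_0\phi$ enters $W$.

If the lemma fails, there are polygons $P_m \to P_0$ with infinite trajectories $\Gamma_m$ which avoid $W$ and whose initial directions tend to $G_0\phi$. Pass to a subsequence along which the initial conditions converge and, for each $j$, the $j$-th reflection is eventually on a fixed side and its time and position converge. The number of reflections in a bounded time is bounded. Hence the $\Gamma_m$ converge to an infinite broken line $\Gamma$ in $P_0$, with directions in $G_0\phi$, which obeys the law of reflection except possibly at vertices. Two successive visits of $\Gamma$ to vertices would bound a generalized diagonal, so there is at most one visit. A tail of $\Gamma$ is therefore an infinite trajectory, and it enters $W$. Then so does $\Gamma_m$ for large $m$, a contradiction.
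\end{proof}

\begin{lemma}\label{lemma - residual}
The generic polygons are residual in $\PP$.
\end{lemma}
\begin{proof}
For (G1), fix boxes $U_1,V_1,U_2,V_2$. Among the polygons for which they are admissible, the condition $\TT(U_1,V_1)\cap\TT(U_2,V_2)\neq\emptyset$ is open. Consider the rational polygons whose group $G_0$ is so large that each of its orbits meets all four arcs. These are dense, since the vectors in $\pi\mathbb{Q}^r$ with bounded denominators form a discrete set. For such a polygon and any directions $\theta_1,\theta_2$, the boxes $U_i$ and $V_i$ lift to nonempty open sets for the flow in direction $\theta_i$ on the closed surface. By (II) the condition holds. We now intersect over all choices of four boxes.

For (G2), fix a box $W$. For each rational $P_0$ admitting $W$, with parameter $\alpha_0$, take $\phi$, $\rho$ and $\mathcal{N}$ from Lemma \ref{lemma - small balls}. For $P \in \mathcal{N}$ write $\beta=\alpha-\alpha_0$, and shrink $\mathcal{N}$ so that $|2\langle k_i,\beta\rangle|<\rho$ for all $i$. For $1\leq j \leq r$ let
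\[ \mathcal{O}_j(W)=\bigcup_{P_0}\Bigl\{P \in \mathcal{N} : \beta_j>\sum_{i \neq j}|\beta_i|\Bigr\}.\]
This set is open, and its closure contains each $P_0$. So it is dense among the polygons admitting $W$. Hence there is a residual set of $P$ which lie in $\mathcal{O}_j(W)$ for every $j$ and every admissible $W$.

Given such a $P$ and $W$, we obtain $r$ rational polygons whose vectors $\beta$ form a diagonally dominant matrix, and therefore a basis of $\R^r$. The levels $h$ of an infinite set $\mathcal{S}$ of sheets are unbounded, so $\langle h,\beta\rangle$ is unbounded on $\mathcal{S}$ for one of these polygons. Between adjacent sheets the number $\theta-2\langle h,\beta\rangle$ changes by less than $\rho$. As $\mathcal{S}$ is connected, on some sheet of $\mathcal{S}$ this number is within $\rho$ of $\phi$ modulo $2\pi$. The group $G_0$ contains the reflection in $s_1$ and the rotation by $2\langle h,\alpha_0\rangle$. So the direction \eqref{eqn - direction} on that sheet is within $\rho$ of $G_0\phi$, and Lemma \ref{lemma - small balls} gives (G2).

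For (G3), each of the countably many equations defines a closed subset of $\PP$, and we discard its boundary, which is nowhere dense.
\end{proof}

In other words, an irrational polygon looks locally like a nearby rational one, but in a direction which drifts slowly with the level. An infinite connected set of sheets must drift through a minimal direction. In particular, in a generic polygon every trajectory which takes infinitely many directions is dense.

We next use (G3) to find out what lies beside a vertical cylinder. Let $H$ be the group of finite integer combinations of oriented edges of $M$, modulo the boundaries of the sheets. An oriented saddle connection defines a class in $H$. Each class $c$ has a holonomy $\hol(c) \in \mathbb{C}$, the sum of its edge vectors, and an algebraic intersection number with every closed curve in $M$.

Let $Z^h$ denote the shift of levels by $h$, and let $e_i$ be the $i$-th side of $P_0^+$. Every class can be written as $c=\sum f_i(Z)e_i$ with Laurent polynomials $f_i$, and then $\hol(c)=\sum f_i(z)w_i$. Up to sign, the boundaries of the sheets are the shifts of $\sum e_i$ and of $\sum Z^{-k_i}e_i$.

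\begin{lemma}\label{lemma - holonomy}
Let $P$ be generic and $c \in H$. Then $\hol(c)=0$ if and only if $c$ has zero intersection number with every closed curve in $M$.
\end{lemma}
\begin{proof}
Put $\Delta=Z^{-k_2}-1$. Suppose that $\hol(c)=0$. By (G3), $\sum f_i(z)w_i=0$ for all nearby polygons. With $\alpha$ fixed, write $w_i=\ell_ie^{ia_i}$ with $\ell_i$ real. The vector $(\ell_i)$ ranges over an open subset of the subspace of $\R^n$ defined by $\sum \ell_ie^{ia_i}=\sum\ell_ie^{-ia_i}=0$. So $(f_i(z))_i$ is a complex linear combination of $(1)_i$ and $(z^{-k_i})_i$. Since $k_1=0$, this gives
\[ \Delta\cdot(f_i-f_1)=(f_2-f_1)(Z^{-k_i}-1) \]
at $Z=z$. As $\alpha$ ranges over an open set, this is an identity of Laurent polynomials. Therefore
\[ \Delta c=(\Delta f_1+f_1-f_2)\sum_i e_i+(f_2-f_1)\sum_i Z^{-k_i}e_i=0 \quad\text{in $H$}.\]
Thus $c=Z^{-mk_2}c$ for every $m$, and for large $m$ this shift is disjoint from any given closed curve.

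Conversely, suppose that all the intersection numbers vanish, and represent $c$ by a finite chain of edges. Counting crossings along paths from a base point gives an integer function $Y$ on the sheets with $\partial Y=c$. Only finitely many edges separate different values of $Y$. Each sheet is joined to its shift by $k_2$ across one copy of $s_1$ and one copy of $s_2$, so $\Delta Y$ has finite support. Hence $\Delta c=\partial(\Delta Y)$ is zero in $H$, and $(z^{-k_2}-1)\hol(c)=0$. Since $s_2$ is not horizontal, $z^{-k_2}\neq 1$.
\end{proof}

\begin{lemma}\label{lemma - symmetric}
If $P$ is generic, then the midpoint of every vertical saddle connection lies in $F$.
\end{lemma}
\begin{proof}
Let $\gamma$ be a vertical saddle connection and let $\gamma'=\tau(\gamma)$, with both oriented upward. If $\gamma'=\gamma$, then $\tau$ reverses $\gamma$ and fixes its midpoint. Suppose instead that they are distinct, and hence disjoint.

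They have equal holonomy. By Lemma \ref{lemma - holonomy} there is a locally constant integer function $Y$ on $M\setminus(\gamma\cup\gamma')$ which, from left to right, increases by one across $\gamma$ and decreases by one across $\gamma'$. Normalize $Y$ to vanish at some point of $F\setminus(\gamma \cup \gamma')$. Since $\tau$ exchanges $\gamma$ with $\gamma'$ and preserves left and right, $Y+Y\circ\tau$ has no jumps. So it is identically zero.

If the values of $Y$ beside $\gamma$ are $m$ and $m+1$, then those beside $\gamma'$ are $-m$ and $-m-1$. As $m+\frac12\neq -m-\frac12$, the indicator function of $\{Y>m\}$ jumps across $\gamma$ but not across $\gamma'$. Thus $\gamma$ alone has zero intersection number with every closed curve. Lemma \ref{lemma - holonomy} gives $\hol(\gamma)=0$, which is absurd.
\end{proof}

The next lemma is a form of (I) for the noncompact surface $M$.

\begin{lemma}\label{lemma - bounded rays}
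Suppose that an infinite ray in direction $\theta$ meets only finitely many sheets. Then $M$ has a saddle connection $\gamma$ in direction $\theta$. If the ray is not periodic, then $\gamma$ can be chosen so that the ray meets every open segment which crosses $\gamma$ transversally.
\end{lemma}
\begin{proof}
If the ray is periodic, use the boundary of its cylinder. Otherwise let $M_0$ be the union of the sheets it meets. Glue each boundary edge of $M_0$ by a translation to the corresponding edge of a copy of $M_0$ rotated by $\pi$. This gives a closed translation surface, in which the ray is dense in a minimal piece, by (I). The closure of this piece lies in $M_0$, so it is not the whole surface. Take for $\gamma$ a saddle connection in its boundary.
\end{proof}

Choose a side, left or right, of a vertical saddle connection $\gamma$. At each end of $\gamma$, turning through the angle $\pi$ on that side leads to a vertical leaf. We call these two leaves the \emph{continuations} of $\gamma$ on that side.

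\begin{lemma}\label{lemma - two sides}
Let $P$ be generic, and choose a side of a vertical saddle connection $\gamma$. Either a cylinder borders $\gamma$ on that side, or both continuations are infinite rays which meet infinitely many sheets.
\end{lemma}
\begin{proof}
By Lemma \ref{lemma - symmetric}, $\tau$ preserves $\gamma$ and exchanges the two continuations, so we need only consider the upper one, $\gamma_1$. Suppose that it is a saddle connection. The leaves running close to $\gamma$ and $\gamma_1$ on the chosen side meet $F$ near both midpoints. They are therefore closed, and a cylinder borders $\gamma$.

Otherwise $\gamma_1$ is an infinite ray, and it is not periodic since it begins at a vertex. If it met only finitely many sheets, then by Lemmas \ref{lemma - symmetric} and \ref{lemma - bounded rays} it would meet $F$. It would then be symmetric about a point, and so would end at a vertex.
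\end{proof}

In the second case we say that this side of $\gamma$ is \emph{free}.

At this point we know that on leaving a vertical cylinder one either enters another cylinder or reaches a free side. By (G2), the continuations along a free side are dense in the phase space, and an unbounded chain of cylinders contains a leaf through any given open set. It remains to join two such leaves by trajectories of all large lengths.

Let $\sigma$ be a segment in $M$ from $p$ to $q$ which is not vertical. We describe the case in which it runs from left to right; the other case is symmetric. Call $\sigma$ a \emph{crossing} if it is divided into finitely many pieces, each of which lies in a vertical cylinder except for its endpoints. Let $\Lambda^-(s)$, $s\leq 0$, be the upward path ending at $p$ obtained as a limit of vertical leaves from the left. Let $\Lambda^+(s)$, $s \geq 0$, be the upward path starting at $q$ obtained as a limit from the right. We regard these paths as moving in the phase space of $P$.

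\begin{lemma}\label{lemma - twisting}
For each crossing $\sigma$ there is a number $g>0$ with the following property. Suppose that $A\subset(-\infty,0]$ and $B\subset[0,\infty)$ are compact, that $\Lambda^-(A)\subset U$ and $\Lambda^+(B)\subset V$, and that $B-A$ contains an interval of length $g$. Then $\TT(U,V)$ contains a half-line.
\end{lemma}
\begin{proof}
Let $p=p_0,p_1,\ldots,p_m=q$ be the points dividing $\sigma$. Let the $j$-th piece have horizontal width $b_j$ and lie in a cylinder of circumference $L_j$. The vector of $\sigma$ is $(b,c)$, where $b=\sum b_j$. Fix $\eta>0$ so that the vertical leaf through each $p_j$ extends for a distance $\eta$ in both directions. Put
\[ \mathcal{U}=\{u>0 : \operatorname{dist}(ub_j/b,\,L_j\Z)<\eta/m \text{ for } j=1,\ldots,m\}.\]
This is the set of times at which a linear flow on a torus returns to a neighborhood of zero, so it has bounded gaps.

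For $u \in \mathcal{U}$, let $\Gamma_u$ be the unit-speed line with $\Gamma_u(0)=p$ in the direction $(b,c+u)$. While crossing a width $b_j$ it rises by $ub_j/b$ more than $\sigma$ does, which is within $\eta/m$ of a whole number of turns around the $j$-th cylinder. By induction, $\Gamma_u$ meets no vertex and finishes the $j$-th piece on the leaf through $p_j$, less than $j\eta/m$ from $p_j$. So at time $|(b,c+u)|$ it is at a height $d_u$ above $q$, with $|d_u|<\eta$. Set
\[ t_u=|(b,c+u)|-d_u=u+O(1).\]
There is a $g$, depending only on $\sigma$, such that every interval of length $g$ sufficiently far to the right contains some $t_u$ with $u \in \mathcal{U}$.

Now let $u\to\infty$ in $\mathcal{U}$. The direction of $\Gamma_u$ tends to the vertical. Before time $0$ the line lies strictly to the left of $\Lambda^-$, and after its passage through the last piece it lies strictly to the right of $\Lambda^+$. Hence, for each fixed $S$ and all large $u$, it avoids the vertices on $[-S,t_u+S]$. Moreover,
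\[ \Gamma_u(s)\to\Lambda^-(s) \quad (s \in A), \qquad \Gamma_u(t_u+s)\to\Lambda^+(s) \quad (s \in B),\]
uniformly and in the phase space. So $t_u+B-A\subset\TT(U,V)$ for all large $u\in \mathcal{U}$, and these sets cover a half-line.
\end{proof}

To apply this we need sets of visiting times with large difference sets, and these come from (G1). We write $\Phi_BW\subset V$ if $\Phi_s(x)$ is defined and lies in $V$ for all $s \in B$ and $x \in W$. The first step below is Furstenberg's \cite{Fu}. The device in part (1), of filling every residue modulo a long-lived period, also drives Chaika's construction in \cite{Ch}.

\begin{lemma}\label{lemma - patterns}
Let $P$ be topologically weakly mixing, and let $U$ and $V$ be given.
\begin{enumerate}
\item For each $L>0$ there are a set $W$ and a compact $B\subset(0,\infty)$ with $\Phi_BW\subset V$ and $B+L\Z=\R$.
\item For each $g>0$ there are sets $W_1,W_2$ and compact $A,B\subset(0,\infty)$ with $\Phi_AW_1\subset U$, $\Phi_BW_2\subset V$ and $B-A\supset[0,g]$.
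\end{enumerate}
\end{lemma}
\begin{proof}
Given $U_1,V_1,U_2,V_2$, choose $s \in \TT(U_1,U_2)\cap\TT(V_1,V_2)$. Then
\[ \TT\bigl(U_1\cap\Phi_s^{-1}U_2,\ V_1\cap\Phi_s^{-1}V_2\bigr)\subset\TT(U_1,V_1)\cap\TT(U_2,V_2).\]
By induction, any finite number of the sets $\TT(\cdot,\cdot)$ have a common point. Now fix $\epsilon>0$ and $V'$ with $\Phi_{[0,2\epsilon]}V'\subset V$.

For (1), let $W$ and $c \in \R$ be arbitrary. The sets $\TT(W,\Phi_{j\epsilon}^{-1}V')$ with $0\leq j\leq\lceil L/\epsilon\rceil$ have a common point, so $\TT(W,V')$ contains a progression of step $\epsilon$ and length at least $L$. One of its terms $t$ lies in $[c-\epsilon,c]+L\Z$. Replace $W$ by $W\cap\Phi_t^{-1}V'$ and put $[t,t+2\epsilon]$ into $B$; this covers $[c,c+\epsilon]$ modulo $L$. Repeat for $c=j\epsilon$, $0\leq j\leq \lceil L/\epsilon\rceil$.

For (2), begin with arbitrary $W_1$ and $W_2$. For $j=0,1,\ldots,\lceil g/\epsilon\rceil$ in turn, choose $t_j\in\TT(W_1,U)\cap\TT(W_2,\Phi_{j\epsilon}^{-1}V')$, and replace $W_1$ by $W_1\cap\Phi_{t_j}^{-1}U$ and $W_2$ by $W_2\cap\Phi_{t_j+j\epsilon}^{-1}V'$. Take $A=\{t_j\}$ and $B=\bigcup_j[t_j+j\epsilon,\,t_j+(j+1)\epsilon]$.
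\end{proof}

\begin{lemma}\label{lemma - final}
Let $P$ be generic, with a periodic trajectory perpendicular to $s_1$. Then $P$ is topologically mixing.
\end{lemma}
\begin{proof}
Lift the trajectory to a vertical leaf starting on the first side of $P_0^+$. After two periods it is at the corresponding point of a sheet $P_h^+$, and $z^h=1$ by \eqref{eqn - direction}. By (G3) the equation $(z^h-1)w_1=0$ holds near $P$, which forces $h=0$. So the leaf is closed, and lies in a cylinder $C_0$.

Choose a direction, not vertical, in which $M$ has no saddle connection. Let $\lambda$ be a line in this direction which meets $C_0$ and avoids the vertices in both time directions. Follow $\lambda$ away from $C_0$ in each direction. By Lemma \ref{lemma - two sides}, each time it leaves a cylinder it either enters another or reaches a free side. Fix $U$ and $V$.

\emph{Case 1: in one direction $\lambda$ never reaches a free side.} It then crosses an infinite sequence $C_1,C_2,\ldots$ of cylinders, possibly with repetitions. Let $\Omega_i$ be the union of the $C_j$ with $j \geq i$ and of the saddle connections through which $\lambda$ passes between them. This set is open and connected, so the set $\mathcal{S}_i$ of sheets meeting it is connected.

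We claim that $\mathcal{S}_i$ is infinite. Finitely many sheets contain the initial segments of only finitely many vertical saddle connections. So if $\mathcal{S}_i$ were finite, there would be only finitely many distinct $C_j$, and the time taken to cross each would be bounded below. A whole ray of $\lambda$ would then lie in $\Omega_i$. By Lemma \ref{lemma - bounded rays} this contradicts the choice of direction.

Apply (G2) to $\mathcal{S}_1$ and the upward direction. The interior of the resulting sheet meets some $C_i$, so $C_i$ contains a closed leaf $\Lambda^-$ which enters $U$. Let $L$ be its length, and take $W$ and $B$ from Lemma \ref{lemma - patterns}(1). Applying (G2) to $\mathcal{S}_{i+1}$ gives a closed leaf $\Lambda^+$ in some $C_j$, $j>i$, which enters $W$. Let $\sigma$ be the part of $\lambda$ from its intersection with $\Lambda^-$ in $C_i$ to its intersection with $\Lambda^+$ in $C_j$. This is a crossing.

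The path $\Lambda^+$ is in $V$ at all times in a translate $B'$ of $B$. The path $\Lambda^-$ is in $U$ at all times in a progression $A=\{s_0,s_0-L,\ldots,s_0-KL\}$, where $K$ is as large as we wish. Since $B'$ is bounded and $B'+L\Z=\R$, the set $B'-A$ contains an interval of length $KL-\operatorname{diam}B'$. For large $K$, Lemma \ref{lemma - twisting} applies.

\emph{Case 2: $\lambda$ reaches a free side in both directions.} Let $\sigma$ be the crossing between these two sides, oriented from left to right, and let $g$ be its constant from Lemma \ref{lemma - twisting}. After passing one vertex, each of $\Lambda^+$ and $\Lambda^-$ follows a continuation along a free side. Every tail of such a continuation meets an infinite connected set of sheets. So by (G2), $\Lambda^+$ enters every open set at arbitrarily late times. Applying (G2) to the downward direction and reversing velocities, we see that $\Lambda^-$ is in every open set at arbitrarily early times.

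Take $W_1,W_2,A,B$ from Lemma \ref{lemma - patterns}(2). Choose $T_1>\max A$ with $\Lambda^-(-T_1)\in W_1$, and $T_2>0$ with $\Lambda^+(T_2)\in W_2$. Then $\Lambda^-(A-T_1)\subset U$ and $\Lambda^+(B+T_2)\subset V$. The difference of these two sets of times is a translate of $B-A$, so Lemma \ref{lemma - twisting} applies again.

In both cases $\TT(U,V)$ contains a half-line.
\end{proof}

The generic polygons are residual by Lemma \ref{lemma - residual}, so Lemma \ref{lemma - final}, applied to each of the $n$ cyclic labelings of the sides, proves Theorem \ref{theorem - main}.

\end{document}
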